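\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{Final states of 5D vacuum spacetimes with Bianchi IX symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the final state conjecture for the Einstein vacuum equations in dimension $4+1$ in two symmetry classes: the triaxial class of Bizo\'n, Chmaj and Schmidt, and the biaxial class with rotation. The data may be arbitrarily large. Every solution with complete null infinity converges to Minkowski space or to a Myers--Perry black hole, determined by the final Bondi mass and the angular momentum. If the data contain a trapped sphere, then completeness is automatic, and the convergence holds up to the event horizon unless the limit is extremal. Without rotation we also obtain decay rates. The main tool is a correspondence between weak radiation and stationarity, modelled on the one found by Shen for the energy-critical wave equation.
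\end{abstract}

\section{Introduction}

\subsection{Background}

The final state conjecture predicts that the exterior of an isolated vacuum system settles down to a stationary solution. In dimension $3+1$ the known convergence theorems, such as \cite{CK,DHRT,KS}, are perturbative, and Birkhoff's theorem leaves no spherically symmetric vacuum dynamics to study. Bizo\'n, Chmaj and Schmidt \cite{BCS1,BCS2} noticed that dimension $4+1$ does admit asymptotically flat, radiating vacuum metrics which depend on two variables only. We consider the equation ${\rm Ric}(g)=0$ for
\begin{equation}\label{metric}
g=-\Omega^2du\,dv+\frac{r^2}{4}\left(e^{2\phi_1}\omega_1^2+e^{2\phi_2}\omega_2^2+e^{2\phi_3}(\omega_3+2A)^2\right),\qquad \phi_1+\phi_2+\phi_3=0 .
\end{equation}
Here $\omega_i$ are the standard left-invariant forms on $SU(2)=\mathbb S^3$. The functions $\Omega$, $r$, $\phi=(\phi_1,\phi_2,\phi_3)$ and the one-form $A$ live on the $(u,v)$ plane. We treat two classes.
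\begin{itemize}
\item[(T)] The \emph{triaxial} class: $A=0$.
\item[(R)] The \emph{rotating biaxial} class: $\phi_1=\phi_2$.
\end{itemize}
In class (R) the equations give $dA=2Jr^{-5}e^{-2\phi_3}\Omega^2du\wedge dv$, where the constant $J$ is a multiple of the angular momentum. In class (T) we put $J=0$. The Hawking mass $m$ and the functions $N,\kappa,\gamma,\psi$ are defined by
\[
N=1-\frac{2m}{r^2}=-\frac{4r_ur_v}{\Omega^2},\qquad \kappa=-\frac{\Omega^2}{4r_u},\qquad \gamma=\frac{\Omega^2}{4r_v},\qquad \psi=r^{3/2}\phi .
\]

\paragraph{Stationary solutions} The Myers--Perry metrics with equal spins \cite{MP,KLR} are
\begin{equation}\label{MP}
-\frac{\Delta\,dt^2}{zH^2}+\frac{z\,dz^2}{4\Delta}+\frac z4(\omega_1^2+\omega_2^2)+H^2\left(\frac{\omega_3}{2}-\frac{\mu a\,dt}{zH^2}\right)^2,
\end{equation}
where $\Delta=z^2-\mu z+\mu a^2$ and $H^2=z+\mu a^2/z$. They belong to class (R), with $r^3=zH$, mass $M=\mu/2$ and $J=\mu a$. For $M>0$ there is a horizon exactly when $J^2\le 2M^3$. Its radius $r_*$ is the largest root of
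\[
r_*^3+J^2r_*^{-3}=(2M)^{3/2}.
\]
The case $J^2=2M^3>0$ is called extremal, and there $r_*^3=|J|$. For $J=0$ we get the Schwarzschild--Tangherlini metric, which is Minkowski space, with $r_*=0$, if $M=0$. We denote by $\hat\phi,\hat\psi,\hat m,\hat N$ the values of $\phi,\psi,m,N$ for \eqref{MP}, regarded as functions of $r$, and define $\hat\sigma>0$ by $\hat\sigma^2\hat N=\Delta/(zH^2)$.

\paragraph{Small perturbations} Dafermos--Holzegel \cite{DH} proved that the Schwarzschild--Tangherlini metric is orbitally stable in class (T). Holzegel \cite{Hol} proved asymptotic stability, with rates, for small biaxial perturbations without rotation. For \eqref{MP} with $J\ne0$ there is the linear mode analysis of Murata--Soda \cite{MS}. We know of no proof of nonlinear asymptotic stability in class (T), or in class (R) with $J\neq0$.

\paragraph{Large data} The simulations in \cite{BCS1,BCS2} indicate that non-rotating solutions either disperse or settle down to a Schwarzschild--Tangherlini black hole, apart from critical solutions with naked singularities. As far as we know, no large data convergence theorem was available in either class. The closest results concern a spherically symmetric massless scalar field in dimension $3+1$, and are due to Christodoulou \cite{Chr} and Dafermos--Rodnianski \cite{DR1}. That field has no potential. The fields $\phi$ move in the exponential potential of Bianchi IX cosmology.

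\paragraph{Soliton resolution} For radial nonlinear waves, large data asymptotics have been obtained by the channel of energy method of Duyckaerts--Kenig--Merle \cite{DKM}. Examples with a single final state are exterior wave maps \cite{KLS} and, recently, the Skyrme model \cite{Jeong}.

\subsection{Main topic and idea}

We borrow our strategy from Shen \cite{Shen}. He showed that a radial solution of the 3D energy-critical wave equation is close to a sum of ground states whenever its local radiation is weak, by reconstructing the solution from large radii inwards. Since the radiation profile is square integrable, this applies at most times.

\paragraph{Main observation} For the metrics \eqref{metric} the radiation profile is the news function $G(u)=\lim_{v\to\infty}\psi_u$, and the Bondi mass loss formula puts it in $L^2$. We show that, at late times, weak local radiation forces the metric to be close to a stationary one at \emph{every} radius outside the horizon of that stationary metric.

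\paragraph{General idea} A limit of time translates emits no radiation and receives none. We prove that such a limit is stationary at large radii, and then carry the convergence inwards by treating the radius as the evolution variable. Positivity of the Hawking mass leaves \eqref{MP} as the only candidate. This step needs no red-shift, so it covers extremal limits. To reach the event horizon we use a red-shift identity from which the large potential cancels.

\subsection{Main results}

A smooth solution of class (T) or (R) on $\mathcal D=\{0\le u<u_*,\ v>v_0(u)\}$ is called a \emph{complete exterior} if the following hold.
\begin{itemize}
\item[(i)] We have $r>0$, $r_u<0<r_v$ and $m\ge0$, and $r\to\infty$ as $v\to\infty$. The function $v_0$ is continuous and non-decreasing. Either it is bounded, or $r$ extends continuously by zero to the curve $v=v_0(u)$.
\item[(ii)] On the cone $u=0$ we have $|\partial_r\psi|\lesssim r^{-1}$ for large $r$.
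\item[(iii)] Null infinity is complete: $\int_0^{u_*}\gamma(u,\infty)\,du=\infty$.
\end{itemize}
Condition (i) describes the past of null infinity, for data with a regular centre or for data on two null cones. We normalize the coordinates by $\kappa(0,v)=1$ and $\gamma(u,\infty)=1$, so that $u\in[0,\infty)$. In the coordinates $(u,r)$ the first term of \eqref{metric} is $-4\gamma^2Ndu^2-4\gamma\,du\,dr$. The Bondi mass $M(u)=m(u,\infty)$ is non-increasing, and we write $M_0=M(0)$ and $M_f=M(\infty)$.

\begin{theorem}\label{main}
Every complete exterior satisfies $J^2\le2M_f^3$ and converges to the metric \eqref{MP} with parameters $(M_f,J)$. More precisely, let $\rho>r_*$. For large $u$ the outgoing cone contains all radii $r\ge\rho$, and as $u\to\infty$
\begin{gather*}
\sup_{r\ge\rho}\left(|m-\hat m|+|\gamma-\hat\sigma|+|\kappa-\hat\sigma|+|\phi-\hat\phi|+|\partial_r(\phi-\hat\phi)|+|\psi_u-G(u)+\hat\sigma\hat N\hat\psi'|\right)\to0,\\
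\int_\rho^\infty\left(r^3|\partial_r(\phi-\hat\phi)|^2+r|\phi-\hat\phi|^2\right)dr\to0 .
\end{gather*}
The remaining mass is radiated: $M_0=M_f+\frac16\int_0^\infty|G|^2du$.
\end{theorem}

For black holes no assumption on the future is needed. Consider smooth characteristic data of class (T) or (R) on $\{u=0,\ v\ge0\}\cup\{v=0,\ 0\le u\le u_1\}$. We call them \emph{trapped data} if
\begin{itemize}
\item on the outgoing cone $r_v>0$, $r\to\infty$, and (ii) holds;
\item on the ingoing segment $r>0$, $r_u<0$, and $r_v(u_1,0)\le0$.
\end{itemize}
After shortening the segment we may assume that $u_1$ is the first zero of $r_v$ on it. Let $r_0=r(u_1,0)$.

\begin{theorem}\label{bh}
The development of any trapped data contains a complete exterior, bounded to the future by a regular event horizon, and $r_*\ge r_0$. Suppose that the limit is not extremal; this is automatic if $r_0^3>|J|$, and in particular if $J=0$. Then $r\to r_*$ along the event horizon, and
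\[
|m-\hat m(r)|+|\phi-\hat\phi(r)|+\left|\frac{\phi_u}{r_u}-\hat\phi'(r)\right|+\left|\frac{\phi_v}{\kappa}-\hat N\hat\phi'(r)\right|\to0
\]
as $\min(u,v)\to\infty$, uniformly up to and including the horizon $u=\infty$. Here the hatted functions are continued smoothly across $r_*$.
\end{theorem}

\begin{theorem}\label{rate}
Consider trapped data with $J=0$ and $\int r^p|\partial_r\psi|^2dr<\infty$ on the initial outgoing cone, where $0<p<2$. Then for every $\alpha\in(0,p)$, up to and including the horizon,
\[
|\phi|\lesssim r^{-1}(1+\min(u,v))^{-\alpha/2},\qquad M(u)-M_f\lesssim(1+u)^{-\alpha}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{bh} contains the asymptotic stability of Schwarzschild--Tangherlini in class (T), and of every non-extremal black hole \eqref{MP} in class (R). Indeed, nearby data on cones that cross the horizon are trapped and have $r_0^3>|J|$. The inequalities $r_0\le r_*$ and $M_f\le M_0$ then keep $M_f$ close to the unperturbed mass.
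\end{remark}

\begin{remark}
We do not prove weak cosmic censorship: for data without a trapped sphere, (iii) is a hypothesis. We make no claim on the horizon when the limit is extremal, and we give no rate when $J\ne0$.
\end{remark}

\subsection{Structure of this work}

Section 2 contains the reduced equations, the radiation profile and the classification of stationary solutions. Section 3 gives a weighted bound which is uniform in time. The main observation is proved in Section 4, and Theorem \ref{main} follows in Section 5. Sections 6 and 7 prove Theorems \ref{bh} and \ref{rate}.

\section{Preliminary results}

\paragraph{Notations} Implicit constants may depend on the solution. We put $t=u+v$ and $x=v-u$, so that $\partial_v=\partial_t+\partial_x$ and $\partial_u=\partial_t-\partial_x$. Gradients in $\phi$ are taken within the plane $\sum\phi_i=0$. We also write $\theta=r^{3/2}\phi_v$ and $\zeta=r^{3/2}\phi_u$.

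\subsection{The reduced equations}

Let $x_i=e^{2\phi_i}$. The metric $\frac14\sum x_i\omega_i^2$ has Ricci eigenvalues $R_1=2(x_1^2-(x_2-x_3)^2)$ and cyclic permutations. Their sum is $6(1-V)$ and their trace-free part is $3\nabla V$, where
\[
V(\phi)=1-\frac23\sum e^{-2\phi_i}+\frac13\sum e^{4\phi_i}=\frac43|\phi|^2+O(|\phi|^3).
\]
The components of ${\rm Ric}(g)=0$ along the spheres read
\[
r^{-3}\nabla^a\left(r^3\nabla_a\log(re^{\phi_i})\right)=r^{-2}R_i-8\delta_{i3}J^2r^{-8}e^{-2\phi_3},
\]
with $\nabla_a$ the connection of $-\Omega^2du\,dv$. The null components are $\partial_v(\Omega^{-2}r_v)=-\frac13r\Omega^{-2}|\phi_v|^2$ and its analogue in $u$. In terms of
\[
W(r,\phi)=V(\phi)+\tfrac43J^2r^{-6}e^{-2\phi_3}
\]
these equations become
\begin{gather}
r_v=\kappa N,\qquad r_u=-\gamma N,\qquad r_{uv}=-\frac{2\kappa|r_u|}{r}(1-N-W),\label{eqr}\\
m_v=\frac{|\theta|^2}{6\kappa}+rr_vW,\qquad m_u=-\frac{|\zeta|^2}{6\gamma}+rr_uW,\label{eqm}\\
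\partial_v\log\gamma=\frac{|\theta|^2}{3r^2r_v},\qquad\partial_u\log\kappa=\frac{|\zeta|^2}{3r^2r_u},\label{eqk}\\
\phi_{uv}+\frac{3}{2r}(r_u\phi_v+r_v\phi_u)=-3P\nabla W,\qquad P=\frac{\kappa|r_u|}{r^2}.\label{eqphi}
\end{gather}
The last one is equivalent to
\begin{equation}\label{eqpsi}
\psi_{uv}=-P\cF,\qquad\cF=3r^{3/2}\nabla W+\left(\tfrac34N+3(1-N-W)\right)\psi .
\end{equation}

\begin{lemma}\label{pot}
If $\phi\ne0$, then $\phi\cdot\nabla V>0$, and hence $V>0$.
\end{lemma}
\begin{proof}
By symmetry assume $\phi_1\ge\phi_2\ge\phi_3$. Then $|\phi_3|\le2\phi_1$, and therefore
\begin{align*}
\tfrac34\,\phi\cdot\nabla V&=\phi_1(x_1-x_2)(x_1+x_2-x_3)-|\phi_3|(x_2-x_3)(x_1-x_2-x_3)\\
&\ge\phi_1(x_1-x_2)(x_1-x_2+x_3)+|\phi_3|x_3(x_2-x_3)>0.\qedhere
\end{align*}
\end{proof}

\subsection{The radiation profile}

Consider a complete exterior. By (ii) and \eqref{eqm} the mass $M_0$ is finite. Since $W\ge0$, we have $0\le m\le M_0$, and along every outgoing or ingoing ray
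\begin{equation}\label{flux}
\int\left(\frac{|\theta|^2}{6\kappa}+rr_vW\right)dv\le M_0,\qquad\int\left(\frac{|\zeta|^2}{6\gamma}+r|r_u|W\right)du\le M_0 .
\end{equation}
Fix a large radius $R$ and let $\mathcal E=\{r\ge R\}$. By (i), every outgoing cone meets the curve $r=R$. From \eqref{eqk} and \eqref{flux} we see that $\gamma(u,\infty)$ exists and is continuous, which justifies our normalization. We also get $\kappa,\gamma,N\le1$ everywhere, and
\begin{equation}\label{near1}
\kappa,\gamma,N=1+O(r^{-2}),\qquad\kappa,\gamma,N\ge0.99\qquad\text{in }\mathcal E.
\end{equation}
The boundary of $\mathcal E$ is thus a timelike curve with slope $dv/du=\gamma/\kappa$ close to $1$.

On an outgoing cone, \eqref{flux} bounds $\int_R^\infty(r^3|\partial_r\phi|^2+rV)dr$. So $\phi$ has a limit at infinity, this limit is $0$ by Lemma \ref{pot}, and $|\phi|\lesssim r^{-1}$. Consequently
\begin{equation}\label{Fexp}
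|\psi|\lesssim r^{1/2},\qquad\cF=\tfrac{35}4\psi+O\left(r^{-1}|\psi|+r^{-9/2}\right)\qquad\text{in }\mathcal E.
\end{equation}
In particular $|P\cF|\lesssim r^{-3/2}$. The limit $G(u)=\lim_{v\to\infty}\psi_u$ therefore exists, and
\begin{equation}\label{rep}
\psi_u=G(u)+\int_v^\infty P\cF\,dv',\qquad\psi_v=\psi_v(0,v)-\int_0^uP\cF\,du'.
\end{equation}
Letting $v\to\infty$ in the equation for $m_u$ gives the mass loss formula
\begin{equation}\label{loss}
M(0)-M(u)=\frac16\int_0^u|G|^2du'.
\end{equation}

\subsection{Stationary solutions}

A solution of \eqref{eqr}--\eqref{eqphi} which is independent of $t$ has $\kappa=\gamma=:\sigma$. As a function of $r$ it satisfies
\begin{equation}\label{ode}
m'=\tfrac16r^3N|\phi'|^2+rW,\qquad\sigma'=\tfrac13r\sigma|\phi'|^2,\qquad(r^3\sigma N\phi')'=3\sigma r\nabla W .
\end{equation}
Suppose that $(\phi,\sigma,m)\to(0,1,M)$ as $r\to\infty$. Continue the solution inwards to the maximal interval $(r_*,\infty)$, $r_*\ge0$, on which it is regular and $N>0$. We call it \emph{admissible} if $m\ge0$ on this interval.

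The next lemma is a version of black hole uniqueness \cite{GIS,MI} in which no regularity is assumed at $r_*$. Its proof uses the hidden $SL(3,\Rm)$ structure of Maison \cite{Mai} and the convexity argument of Mazur and Weinstein \cite{Maz,Wei}.

\begin{lemma}\label{unique}
An admissible solution of class (T) or (R) has $J^2\le2M^3$ and is the exterior of \eqref{MP} with parameters $(M,J)$.
\end{lemma}
\begin{proof}
Suppose first that $r_*>0$. As $m$ is monotone, $N$ has a limit at $r_*$. If this limit were positive, then $\phi'\in L^2$ near $r_*$. Then $\phi$, $\log\sigma$ and $r^3\sigma N\phi'$ would have finite limits, and the solution would extend. So $N\to0$ and $N\le1-r_*^2/r^2$.

Whether or not $r_*>0$, the variable $\lambda=-\int_r^\infty(s^3\sigma N)^{-1}ds$ thus ranges over all of $(-\infty,0)$. Let a dot denote $d/d\lambda$, and put $f^2=\sigma^2N$. Since $\sigma\le1$, \eqref{ode} gives
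\begin{equation}\label{lam}
\int_{-\infty}^0|\dot\phi|^2d\lambda\le6M,\qquad\ddot\phi=3f^2r^4\nabla W,\qquad(\log r)^{\cdot\cdot}=2f^2r^4(1-W).
\end{equation}

\emph{Case $J=0$.} By Lemma \ref{pot} we have $\phi\cdot\ddot\phi\ge0$, so $|\phi|$ is convex. It vanishes at $\lambda=0$ and its derivative is in $L^2(-\infty,0)$. Hence $\phi=0$, $\sigma=1$ and $m=M$.

\emph{Case $J\ne0$.} Now $\phi=(-s/2,-s/2,s)$ and $V=1-\frac43e^s+\frac13e^{4s}$. Separating the cases $e^s\ge1/r$ and $e^s\le1/r$, we get $W\gtrsim r^{-4}$ for small $r$. Since $\int rW\,dr\le M$, it follows that $r_*>0$.

Equations \eqref{ode} imply $(\log f)^\cdot=\sigma r^2(1-N-W)+|\dot\phi|^2/(6r^2\sigma N)$. One more differentiation gives $(\log f)^{\cdot\cdot}=8J^2f^2/H^2$, where $H=re^s$. Put $z=r^2e^{-s}$ and
\[
p_1=\log f^2,\qquad p_2=\log(f^2H^2),\qquad p_3=\log(f^2H^2z).
\]
Then $6\log r=2p_3-p_1-p_2$ and $3s=2p_2-p_1-p_3$. With \eqref{lam} we obtain
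\[
\ddot p_1=16J^2e^{2p_1-p_2},\qquad\ddot p_2=4e^{2p_2-p_1},\qquad\ddot p_3=8e^{p_3}.
\]
The function $p_3$ blows up at $\lambda=0$ and exists for all $\lambda<0$. Hence $e^{p_3}=c^2/(4\sinh^2c\lambda)$ for some $c\ge0$, read as $1/(4\lambda^2)$ if $c=0$.

As $\lambda\to-\infty$ we have $\dot p_3\to2c$, and $\dot p_1,\dot p_2$ have limits in $[-\infty,\infty)$ by convexity. Because $r\to r_*>0$, the limit of $(\log r)^\cdot$ is zero, so both limits are finite. Because $\dot s\in L^2$, the limit of $\dot s$ is zero too. Thus $\dot p_1,\dot p_2\to2c$.

Choose $\mu>0$ with $\mu^2-4J^2/\mu=c^2$, and let $a=J/\mu$. The metric \eqref{MP} is admissible and has $e^{p_3}=\Delta$ and $\dot z=2\Delta$. It therefore has the same constant $c$ and the same $p_3$. Let $d=(d_1,d_2)$ be the difference between the two pairs $(p_1,p_2)$. Then $d\to0$ as $\lambda\to0$, because $p_1,s\to0$, and $\dot d\to0$ as $\lambda\to-\infty$. Monotonicity of the exponential gives
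\[
(2d_1-d_2)\ddot d_1+(2d_2-d_1)\ddot d_2\ge0 .
\]
So the norm $(d_1^2-d_1d_2+d_2^2)^{1/2}$ is convex. It vanishes at $0$ and is $o(|\lambda|)$ at $-\infty$, hence it is zero. The two solutions coincide, $\mu=2M$, and $c^2\ge0$ means $J^2\le2M^3$.
\end{proof}

\section{Energy estimates in the far region}

The bounds \eqref{flux} do not prevent mass from drifting to large radii without reaching null infinity. We exclude this with a variant of the $r^p$ method of Dafermos--Rodnianski \cite{DR3}. Our weight decays towards the past, so no decay of the solution at $r=R$ is needed.

\begin{lemma}\label{far}
In $\mathcal E$ we have, uniformly in $u$,
\[
|\psi|\lesssim r^{1/4},\qquad|\psi_v|+|\psi_u-G(u)|\lesssim r^{-3/4},\qquad0\le M(u)-m\lesssim r^{-1/2}.
\]
\end{lemma}
\begin{proof}
By \eqref{Fexp} and \eqref{rep}, $|\psi_v|+|\theta|\lesssim r^{-1/2}$. Hence $|\gamma_v|+|r_{uv}|\lesssim r^{-3}$ and $\cF=\frac{35}4\psi+O(r^{-1/2})$. Fix $T>0$ and put $D=(10r+T-u)^{-3/2}$ for $u\le T$. Then $D_v<0$ and
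\[
\partial_u(r^2D)\le rD\left(-2\gamma N+\tfrac3{20}(1+10\gamma N)\right)\le-0.3\,rD .
\]
Using \eqref{eqpsi}, and taking $R$ large enough, we get
\begin{align*}
&\partial_u\left(\frac{r^2D|\psi_v|^2}{r_v}\right)+\frac{35}4\partial_v\left(\gamma D|\psi|^2\right)\\
&\quad=\frac{|\psi_v|^2}{r_v}\left(\partial_u(r^2D)-\frac{r^2Dr_{uv}}{r_v}\right)+\frac{35}4|\psi|^2\partial_v(\gamma D)-2\gamma D\psi_v\cdot\left(\cF-\frac{35}4\psi\right)\\
&\quad\le-0.2\,rD|\psi_v|^2+CDr^{-2}+CDr^{-1/2}|\psi_v|\ \le\ C'Dr^{-2}.
\end{align*}
Integrate over $\mathcal E\cap\{u\le T,\ v\le\bar v\}$ and let $\bar v\to\infty$. The integral of $Dr^{-2}$ is bounded independently of $T$, and so is the term on $u=0$, by (ii). The term on $v=\bar v$ has a favourable sign, as does the $\psi_v$ term on $r=R$. The remaining term on $r=R$ is at most $C\int_0^T(10R+T-u)^{-3/2}du\lesssim1$.

It follows that $\int_R^\infty r^{1/2}|\partial_r\psi|^2dr\lesssim1$ on the cone $u=T$. By Cauchy--Schwarz, $|\psi|\lesssim r^{1/4}$. The other bounds now follow from \eqref{rep} and \eqref{eqm}.
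\end{proof}

\section{Stationarity of almost non-radiative solutions}

Write $b=\psi_u-G(u)$ and $Y=(r,m,\kappa,\gamma,\psi,\psi_v,b)$. For a stationary solution we take $b=\psi_u$.

\begin{proposition}\label{tool}
Let $T_n\to\infty$ be such that $\int_{|u-T_n|\le L}|G|^2du\to0$ for every $L$. Let $Y_n,G_n$ be the translates of $Y,G$ which move the point $\{u=T_n,\ r=R\}$ to the origin. After passing to a subsequence, there is an admissible stationary solution $\hat Y(x)$ of mass $M_f$, with maximal interval $x>x_*$, such that $Y_n$ is eventually defined on each compact subset of $\{x>x_*\}$ and converges to $\hat Y$ uniformly there.
\end{proposition}

The proof has four steps. We extract a non-radiative limit in the far region, improve its decay, show that it is stationary, and then move inwards.

\subsection{Step one}

The curves $r_n=R$ are uniformly Lipschitz. We may assume that they converge to a curve contained in $\{|x|\le|t|/50\}$. Let $\mathcal E_\infty$ be the open region to its right. On compact subsets of $\mathcal E_\infty$ the $Y_n$ are bounded by Lemma \ref{far}. We claim that they are also equicontinuous.

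The $v$-derivatives of $r,m,\psi,\gamma,b$ are bounded. The $u$-derivatives of $r,m,\psi,\kappa,\psi_v$ are $O(1+|G_n|^2)$, and $|G_n|^2\to0$ in $L^1_{\rm loc}$. This settles $r,m,\psi$. For $\gamma$ and $\kappa$ we use
\begin{equation}\label{kg}
\log\gamma=-\int_v^\infty\frac{|\theta|^2}{3r^2\kappa N}dv',\qquad\log\kappa=-\int_{-T_n}^u\frac{|\zeta|^2}{3r^2\gamma N}du',
\end{equation}
where $\theta=\psi_v-\frac{3\kappa N}{2r}\psi$ and $\zeta=G_n+b+\frac{3\gamma N}{2r}\psi$. The tails of both integrals are uniformly small by \eqref{flux}. The first integrand is equicontinuous in $u$. The second is Lipschitz in $v$ with constant $O(1+|G_n|^2)$. This settles $\gamma,\kappa$, and hence $P\cF$. Finally \eqref{rep} and Lemma \ref{far} settle $b$ and $\psi_v$.

A subsequence therefore converges locally uniformly in $\mathcal E_\infty$. In Steps two and three, $Y$ denotes the limit. It solves the first order equations in \eqref{eqr}--\eqref{eqk}, and \eqref{eqpsi}. It satisfies \eqref{near1}, \eqref{Fexp}, $|\psi|\lesssim r^{1/4}$, $m=M_f+O(r^{-1/2})$, and \eqref{kg} with $-\infty$ in place of $-T_n$. It is non-radiative in both time directions:
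\begin{equation}\label{nonrad}
\psi_u=\int_v^\infty P\cF\,dv',\qquad\psi_v=-\int_{-\infty}^uP\cF\,du'.
\end{equation}

\subsection{Step two}

\begin{lemma}\label{decay}
The limit satisfies $|\psi|\lesssim r^{-2}$ in $\mathcal E_\infty$.
\end{lemma}
\begin{proof}
Let $B(\rho)=\sup_{r=\rho}|\psi|$, and suppose that $\rho^2B(\rho)$ is unbounded. Put $w(s)=\max(s^{1/2},s^{-2})$. The number $S_k=\sup_\rho B(\rho)/w(\rho/k)$ is finite, and $k^2S_k\to\infty$. Choose $\rho_k$ with $B(\rho_k)\ge\frac12S_kw(\rho_k/k)$. Since $w(s)\ge s^{-2}$ and $w(ss')\le w(s)w(s')$,
\[
\rho_k^2B(\rho_k)\to\infty,\qquad\rho_k\to\infty,\qquad B(\rho)\le2B(\rho_k)w(\rho/\rho_k).
\]
Pick a point where $r=\rho_k$ and $|\psi|\ge B(\rho_k)/2$. Move it to $(t,x)=(0,1)$, rescale the coordinates by $\rho_k$, and divide $\psi$ by $B(\rho_k)$.

We have $r_x=1+O(r^{-2})$ and $r_t=O(r^{-2})$. So the rescaled domains exhaust $\{x>0\}$, and $r/\rho_k\to x$ locally uniformly. Formula \eqref{nonrad} bounds the rescaled gradients. By \eqref{Fexp} and dominated convergence, a subsequence tends to a function $\chi\not\equiv0$ with $|\chi|\le2w(x)$, $\chi_{xx}-\chi_{tt}=\frac{35}4x^{-2}\chi$, and
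\[
\chi_t(t,x)=\frac{35}8\int_x^\infty\left(\chi(t+s-x,s)-\chi(t-s+x,s)\right)\frac{ds}{s^2}.
\]
Fix $x_0>0$. Differentiating this formula repeatedly gives $|\partial_t^j\chi|\lesssim x^{1/2-j}$ for $x\ge x_0$, and
\[
\partial_t^4\chi(t,x)=\frac{35}8\int_x^\infty\int_{|t'-t|\le s-x}\partial_t^4\chi(t',s)\,dt'\frac{ds}{s^2}.
\]
In the norm $\sup_{x\ge x_0}x^{7/2}|\cdot|$ the operator on the right has norm at most $\frac{35}4/(\frac72\cdot\frac92)<1$. Hence $\partial_t^4\chi=0$. Being bounded in $t$, the function $\chi$ is independent of $t$. It is then a combination of $x^{7/2}$ and $x^{-5/2}$, and $|\chi|\le2w(x)$ forces $\chi=0$. This is a contradiction.
\end{proof}

From \eqref{nonrad}, \eqref{kg} and \eqref{eqm} we deduce
\begin{equation}\label{better}
|\psi_u|+|\psi_v|+|\theta|+|\zeta|\lesssim r^{-3},\qquad|1-\kappa|+|1-\gamma|+|r_t|\lesssim r^{-7},\qquad|m_t|+W\lesssim r^{-6}.
\end{equation}

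\subsection{Step three}

We show that $Y$ is independent of $t$ in $\mathcal K=\{x\ge X,\ |t|\le2x\}$ for $X$ large. In $\mathcal K$ we have $r=x+O(1)$. The rays in \eqref{kg} and \eqref{nonrad} which start in $\mathcal K$ stay in $\mathcal K$. Below, $o(1)$ refers to $X\to\infty$.

Fix $h\in(0,1]$ and write $\delta Y=Y(t+h,x)-Y(t,x)$. By \eqref{better} the numbers
\[
A_1=\sup_{\mathcal K}x^3|\delta\psi|,\qquad A_2=\sup_{\mathcal K}\left(x^3(|\delta\kappa|+|\delta\gamma|)+x^2(|\delta r|+|\delta m|)\right)
\]
are finite. We have $|\delta P|\lesssim A_2x^{-5}$ and $|\cF|\lesssim x^{-2}$. As a function of $(r,m,\psi)$, $\cF$ satisfies $\partial_\psi\cF=\frac{35}4{\rm Id}+o(1)$ and $|\partial_r\cF|+|\partial_m\cF|\lesssim x^{-3}$. Thus
\[
|\delta(P\cF)|\le\left(\tfrac{35}4+o(1)\right)A_1x^{-5}+CA_2x^{-7}.
\]
Insert this in \eqref{nonrad}, and then integrate $\delta\psi_x=(\delta\psi_v-\delta\psi_u)/2$ from $x=\infty$. The result is
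\[
A_1\le\left(\tfrac{35}{48}+o(1)\right)A_1+CA_2X^{-2}.
\]
So $A_1\lesssim A_2$, and $|\delta\theta|+|\delta\zeta|\lesssim A_2x^{-4}$.

Now \eqref{kg} gives $|\delta\kappa|+|\delta\gamma|\lesssim A_2x^{-8}$. Integrating the equation for $m_v$ from null infinity, where $m=M_f$, gives $|\delta m|\lesssim A_2x^{-6}$. Finally $r_x=N(\kappa+\gamma)/2$ gives $|\delta r_x|\lesssim A_2x^{-5}$, and so $|\delta r|\lesssim A_2x^{-4}$. Altogether $A_2\le CX^{-2}A_2$, with $C$ independent of $h$. Hence $A_1=A_2=0$ for large $X$.

\subsection{Step four}

Let $\hat Y(x)$, $x>x_*$, be the maximal continuation with $r,N>0$ of the stationary solution found in $\mathcal K$. Fix $x_1>x_*$ and $L>0$, and consider the trapezoid
\[
\mathcal T=\{x_1\le x\le x_2,\ |t|\le L+x-x_1\}.
\]
For large $x_2$ its right side lies in $\mathcal K$, where $Y_n\to\hat Y$ uniformly. From every point of $\mathcal T$, both null rays reach the right side within $\mathcal T$.

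We integrate the $v$-equations for $r,m,\gamma,\psi,b$ and the $u$-equations for $\kappa,\psi_v$. Their right sides are smooth functions of $Y$ near the range of $\hat Y$, except that $G_n$ enters the equation for $\kappa$ through $\zeta$. Let $e_n(x)$ be the supremum of $|Y_n-\hat Y|$ over the part of $\mathcal T$ to the right of $x$. As long as this part lies in the domain of $Y_n$ and $e_n(x)$ is below a fixed small number,
\[
e_n(x)\le e_n(x_2)+C\int_x^{x_2}e_n(s)\,ds+C\int_{|u|\le C}\left(|G_n|+|G_n|^2\right)du .
\]
By Gronwall's inequality $e_n(x)\to0$, uniformly in $x$.

The boundary of the domain cannot intervene. If $v_0$ is bounded, the translations send the boundary away to infinity. Otherwise $r=0$ on the curve $v=v_0(u)$, while $r_n$ stays close to $\hat r\ge\hat r(x_1)>0$. A continuity argument therefore gives $e_n(x_1)\to0$. Since $m_n\ge0$, the solution $\hat Y$ is admissible. This proves Proposition \ref{tool}.

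\section{Proof of the main theorem}

By \eqref{loss} we have $G\in L^2(0,\infty)$, so Proposition \ref{tool} applies to every sequence $T_n\to\infty$. By Lemma \ref{unique}, $J^2\le2M_f^3$, and the limit is always the metric \eqref{MP} with parameters $(M_f,J)$.

Restrict the convergence to the cone $u=T_n$, where $\partial_r\psi=\psi_v/(\kappa N)$. We find that the quantities in Theorem \ref{main} tend to zero uniformly on compact subsets of $(r_*,\infty)$. The limit does not depend on the sequence, so this holds as $u\to\infty$. For large $r$, \eqref{near1} and Lemma \ref{far} make all these quantities uniformly small, and give $r^3|\partial_r\phi|^2+r|\phi|^2\lesssim r^{-3/2}$. Both limits in the theorem follow. The mass identity is \eqref{loss}. \qed

\section{Black holes}

In this section we prove Theorem \ref{bh}.

\subsection{Completeness of null infinity}

We follow the scheme of Dafermos \cite{Daf}, which was carried out for class (T) in \cite{DH}. We use the standard local theory of the characteristic problem for the semilinear system satisfied by $(r,\log\Omega,\phi)$. A solution extends as long as $\log r$, $\log\Omega$, $\phi$ and their first derivatives stay bounded.

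By \eqref{eqm}, $m\ge r_0^2/2$ on the data. Normalize $v$ by $\kappa(0,v)=1$. Consider a past subset of a rectangle $[0,\bar u]\times[0,\bar v]$ on which the solution exists and $r_v\ge0$. There
\[
r_0\le r\le r(0,\bar v),\qquad r_0^2/2\le m\le M_0,\qquad\kappa\le1.
\]
By \eqref{flux}, $\int|\theta|^2dv\le6M_0$, so $\phi$ and $W$ are bounded. The identity
\begin{equation}\label{nu}
\partial_v\log|r_u|=\frac{2\kappa}{r}(1-N-W)
\end{equation}
bounds $|r_u|$ above and below. Then \eqref{eqpsi} bounds $\psi_u,\psi_v$, and \eqref{eqk} bounds $\kappa$ from below. So $\Omega^2=4\kappa|r_u|$ is bounded above and below, and the wave equation for $\log\Omega$ bounds its derivatives. Hence no singularity forms on the closure of such a set.

Let $u_*\le u_1$ be the supremum of those $\bar u$ for which the solution exists on $[0,\bar u]\times[0,\infty)$, with $r_v>0$ and $r\to\infty$ on each outgoing ray. Suppose that $\int_0^{u_*}\gamma(u,\infty)du<\infty$; this includes the case $u_*=0$. Since $|r_u|\le\gamma(u,\infty)$, there is $\bar v$ with $r(u,\bar v)\ge2R$ for $u<u_*$.

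The solution extends to $[0,u']\times[0,\bar v]$, where $u'>u_*$ if $u_*<u_1$ and $u'=u_1$ otherwise. We may assume that $r\ge R$, $m\ge0$ and $r_v>0$ on the side $v=\bar v$. In the strip $[0,u']\times[\bar v,\infty)$, as long as $r_v>0$, we have $r\ge R$ and $0\le m\le M_0$. Hence $r_v=\kappa N\ge1/2$ there, by \eqref{eqk} and \eqref{flux}. The bounds above show that the solution exists in the whole strip.

Since $\Omega^{-2}r_v$ is non-increasing in $v$, we get $r_v>0$ on $[0,u']\times[0,\infty)$. This contradicts the definition of $u_*$ or the equality $r_v(u_1,0)=0$.

Thus $\{u<u_*\}$ is a complete exterior, and the solution is smooth up to the event horizon $u=u_*$. As $r\ge r_0$ throughout, Theorem \ref{main} gives $r_*\ge r_0$. If $r_0^3>|J|$, then $r_*^3\ne|J|$ and the limit is not extremal.

\subsection{Convergence up to the horizon}

Assume that the limit is not extremal. Let $\phi_*,\sigma_*,W_*$ be its values at $r_*$. The function $\hat N$ has a simple zero there, and $\hat N'(r_*)=2(1-W_*)/r_*$, so $W_*<1$. Let $r_H(v)$ be the radius of the event horizon. It is non-decreasing, and its limit $r_+$ is at most $r_*$ by Theorem \ref{main}.

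Fix a small $\eta>0$ and put $r_1=r_*+\varepsilon$. In this subsection $o(1)$ denotes a quantity which tends to zero as first $v\to\infty$ and then $\varepsilon\to0$, with $\eta$ fixed. The constants $c,C$ do not depend on $\eta$ or $\varepsilon$.

We use the coordinates $(v,r)$ on $r_H(v)\le r\le r_1$, and put $q=\zeta/r_u$. Along ingoing rays,
\begin{equation}\label{in}
\partial_r\phi=r^{-3/2}q,\quad\partial_r\kappa=\frac{\kappa|q|^2}{3r^2},\quad\partial_r(\kappa N)=\frac{2\kappa}r(1-N-W),\quad\partial_rm=\frac{N|q|^2}6+rW .
\end{equation}
At $r=r_1$, Theorem \ref{main} gives $(\phi,\kappa,N)=(\phi_*,\sigma_*,0)+o(1)$.

\paragraph{The layer where $\kappa\ge\eta$} On a given ingoing ray this layer is an interval $I$ ending at $r_1$. We claim that
\begin{equation}\label{layer}
|I|=o(1),\qquad\phi=\phi_*+o(1),\qquad N=o(1)\qquad\text{on }I.
\end{equation}
By \eqref{in}, $\int_I|q|^2dr\le C\log(1/\eta)$. So $|\phi-\phi_*|\le C_\eta(r_1-r)^{1/2}+o(1)$ on $I$. Hence there is $\ell=\ell(\eta)>0$ such that $1-W\ge\frac34(1-W_*)$ on $I\cap[r_1-\ell,r_1]$.

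Move inwards from $r_1$ within this set. As long as $N\le\frac14(1-W_*)$, we have $\partial_r(\kappa N)\ge c\eta$, and therefore $N\le\eta^{-1}(\kappa N)(r_1)=o(1)$. So this inequality for $N$ persists. Since $\kappa N\ge0$, the set has length $o(1)<\ell$. This proves \eqref{layer}.

\paragraph{The red-shift identity} Equations \eqref{eqk}, \eqref{eqphi} and \eqref{nu} give, in the coordinates $(u,v)$,
\[
\partial_v\left(|r_u||q|^2\right)+6\partial_u(\kappa rW)=-|r_u|\left(\frac3r\theta\cdot q+\frac{2\kappa}r(1-N)|q|^2+6\kappa(6V-5W)\right).
\]
This is a nonlinear form of the red-shift estimate of \cite{DR1,DR2}. The terms containing $W|q|^2$ have cancelled. Let $y(v)=\int_{r_H}^{r_1}|q|^2dr$, which is finite because the horizon is regular. The motion of the endpoint $r=r_1$ contributes a favourable sign, and we obtain
\begin{equation}\label{yprime}
y'\le6\big[\kappa rW\big]_{r_H}^{r_1}+\int_{r_H}^{r_1}\left(-6r(1-N)\partial_r\kappa+30\kappa W\right)dr+\int_{r_H}^{r_1}\frac3r|\theta||q|\,dr .
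\end{equation}
Let $\Lambda$ denote the sum of the first two terms. There are two cases.
\begin{itemize}
\item If $I$ reaches the horizon, then \eqref{layer} gives $\Lambda=-6r_*(1-W_*)K+o(1)$. Here $K=\kappa(r_1)-\kappa(r_H)\ge c\min(y,1)$ by \eqref{in}.
\item If not, then $\kappa$ drops to $\eta$ across $I$. Outside $I$ we use $\kappa\le\eta$, $\partial_r\kappa\ge0$ and $\int rW\,dr\le M_0$. This gives $\Lambda\le6r_*\sigma_*W_*-6r_*(\sigma_*-\eta)+C\eta+o(1)$.
\end{itemize}
In both cases $\Lambda\le-c\min(y,1)+C\eta+o(1)$.

Since $\int\kappa|q|^2dr\le3r_1^2$, the last term of \eqref{yprime} is at most $C\eta^{1/2}+C\eta^{-1/2}S$, where $S=\int\kappa^{-1}|\theta|^2dr$. At fixed $r$ we have $6\partial_vm=\kappa^{-1}|\theta|^2-\kappa N^2|q|^2$. Also
\[
\int\kappa N^2|q|^2dr=3\int r^2N^2\partial_r\kappa\,dr\le C\eta+o(1)
\]
by \eqref{layer}. As $0\le m\le M_0$, it follows that
\[
\int_{v_1}^{v_2}S\,dv\le12M_0(r_1-r_H(v_1))+(C\eta+o(1))(v_2-v_1).
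\]
Hence, for small $\varepsilon$ and all large $v_1<v_2$,
\begin{equation}\label{gron}
y(v_2)\le y(v_1)+\int_{v_1}^{v_2}\left(C\eta^{1/2}-c\min(y,1)\right)dv+C\eta^{-1/2}(r_1-r_H(v_1)).
\end{equation}

Suppose that $r_+<r_*$. By \eqref{layer}, $I$ then never reaches the horizon for large $v$, and so $y\ge1$ if $\eta$ is small. Now \eqref{gron} forces $y\to-\infty$, which is absurd. Thus $r_+=r_*$, and the last term of \eqref{gron} is $o(1)$.

Take $C_1$ with $cC_1\ge2C$. By \eqref{gron}, $y$ cannot stay above $C_1\eta^{1/2}$ forever. Once it has reached this level, it exceeds it by at most $o(1)$. As $\eta$ is arbitrary, $y=o(1)$. With \eqref{in} we conclude that on the whole of $r\le r_1$
\begin{equation}\label{c0}
(r,\phi,\kappa,m,N)=(r_*,\phi_*,\sigma_*,r_*^2/2,0)+o(1).
\end{equation}

\paragraph{Derivatives} Along outgoing rays,
\[
q_v=-\frac{2\kappa}r(1-N-W)q+3\kappa r^{-1/2}\nabla W-\frac3{2r}\theta .
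\]
By \eqref{c0} and \eqref{eqm}, $\int|\theta|^2dv=o(1)$ on the late part of such a ray in $r\le r_1$. The damping coefficient is close to a positive constant, and $q$ is bounded on each fixed ingoing segment. Therefore
\[
q=\frac{3r_*^{1/2}\nabla W(r_*,\phi_*)}{2(1-W_*)}+o(1)=r_*^{3/2}\hat\phi'(r_*)+o(1),
\]
where the second equality is \eqref{ode} at $r_*$. Next, \eqref{eqphi} gives $\theta_u=O(|r_u|)$, and so $\theta=\theta|_{r=r_1}+o(1)=o(1)$.

Finally $\psi_u=o(1)$ at $r=r_1$. Comparing this with Theorem \ref{main}, we get $G(u)\to0$. Theorem \ref{main} now gives the required convergence for $r\ge r_1$. Letting $\varepsilon\to0$ finishes the proof of Theorem \ref{bh}. \qed

\section{Decay rates without rotation}

We prove Theorem \ref{rate} by the vector field method of \cite{DR2,DR3}, which was applied to small biaxial data in \cite{Hol}. Here $J=0$, and we rescale so that $2M_f=1$. Put
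\[
n=1-r^{-2},\qquad\mathcal V=\frac{35+9r^{-2}}{4r^2},\qquad L=\kappa^{-1}\partial_v,\qquad Z=r_u^{-1}\partial_u .
\]
Now $o(1)$ refers to $\min(u,v)\to\infty$. By Section 6 and Lemma \ref{far}, $r|\phi|+|q|+|m-\frac12|+|1-\kappa|=o(1)$ uniformly. Hence $Zr=1$, $Lr=N=n+o(1)r^{-2}$, and
\begin{align*}
ZL\psi&=\mathcal V\psi+o(1)\left(r^{-3}|\psi|+r^{-2}|L\psi|\right),\\
LZ\psi&=\mathcal V\psi-n'Z\psi+o(1)r^{-3}\left(|\psi|+|Z\psi|\right).
\end{align*}
A current is a pair of functions $(\cA,\cB)$. Its divergence is
\[
\frac{\partial_u(\kappa\cA)+\partial_v(|r_u|\cB)}{\kappa|r_u|}=-Z\cA+L\cB+n'\cB+o(1)\left(r^{-2}|\cA|+r^{-3}|\cB|\right).
\]
For a function $h(r)$ we use three currents. The last column is the divergence when all $o(1)$ terms are dropped.
\[
\begin{array}{c|c|c|c}
&\cA&\cB&\text{divergence}\\\hline
X_1[h]&h|L\psi|^2&h\mathcal V|\psi|^2&-h'|L\psi|^2+(nh\mathcal V)'|\psi|^2\\
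X_2[h]&h\mathcal V|\psi|^2&h|Z\psi|^2&(nh'-n'h)|Z\psi|^2-(h\mathcal V)'|\psi|^2\\
X_3[h]&h\psi\cdot L\psi-\frac{nh'}2|\psi|^2&-h\psi\cdot Z\psi+\frac{h'}2|\psi|^2&-2hL\psi\cdot Z\psi+((nh')'-2h\mathcal V)|\psi|^2
\end{array}
\]
Take $f=\frac12-r^{-2}$ and write $s=r^{-2}$. For $X_1[f]-X_2[nf]+X_3[nf']$ the last column adds up to
\[
-2r^{-3}|L\psi+nZ\psi|^2-\tfrac12r^{-3}\left(35-170s+269s^2-106s^3\right)|\psi|^2 .
\]
The cubic is larger than $3$ on a neighbourhood of $[0,1]$. Replace $X_3[nf']$ by $(1-\epsilon)X_3[nf']$ with $\epsilon$ small, and call the resulting current $X$. Its principal divergence is at most $-cr^{-3}(|L\psi|^2+n^2|Z\psi|^2+|\psi|^2)$, and
\[
|\cA|\lesssim|L\psi|^2+|n|r^{-2}|\psi|^2,\qquad|\cB|\lesssim|n||Z\psi|^2+r^{-2}|\psi|^2 .
\]
The mass current $X_0=(m_v/\kappa,\,m_u/r_u)$ is exactly divergence free. By \eqref{eqm} it has
\[
\cA\simeq|L\psi|^2+Nr^{-2}|\psi|^2,\qquad\cB\simeq N|Z\psi|^2+r^{-2}|\psi|^2 .
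\]

Let $0<\beta<2$, and let $h_0$ be a non-increasing cut-off, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Consider
\[
KX_0+X+\epsilon_1X_2[h_0]+\epsilon_1X_1[r^\beta],
\]
with $\epsilon_1$ small and $K$ large. Note that $(nr^\beta\mathcal V)'\simeq-r^{\beta-3}$ for large $r$. At late times this current satisfies $\cA\simeq r^\beta|L\psi|^2+r^{-2}|\psi|^2$ and $\cB\simeq|Z\psi|^2+r^{\beta-2}|\psi|^2$. Its principal divergence is at most
\[
-c\left(r^{\beta-1}|L\psi|^2+r^{-3}|Z\psi|^2+r^{\beta-3}|\psi|^2\right).
\]
Every term that we dropped is $o(1)$ times this expression, so the true divergence obeys the same bound.

Let $\Sigma_\tau$ consist of the ingoing segment $\{v=\tau,\ r\le R\}$, ending on the horizon, and of the outgoing ray from its other end. Put
\[
E_\beta(\tau)=\int_{\Sigma_\tau\cap\{r\le R\}}\left(|Z\psi|^2+|\psi|^2\right)dr+\int_{\Sigma_\tau\cap\{r\ge R\}}r^\beta|L\psi|^2dr .
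\]
For $\beta>0$, Hardy's inequality shows that $E_\beta$ also controls $\int r^{-2}|\psi|^2dr$ on the outgoing ray. By \eqref{rep} and Lemma \ref{far}, $E_p(\tau)$ is finite. Integrate the divergence between two leaves, and drop the non-negative fluxes through the horizon and null infinity. For $0<\beta\le p$ and large $\tau_1<\tau_2$ we get
\[
E_\beta(\tau_2)+\int_{\tau_1}^{\tau_2}E_{\beta-1}(\tau)\,d\tau\lesssim E_\beta(\tau_1).
\]

In particular $E_p$ is bounded. Take $\beta=p-\alpha$. H\"older's inequality gives $E_\beta^{1+1/\alpha}\lesssim E_{\beta-1}E_p^{1/\alpha}$, and therefore $\tau E_\beta(2\tau)^{1+1/\alpha}\lesssim E_\beta(\tau)$. The numbers $e_k=2^{k\alpha}E_\beta(2^k)$ thus satisfy $e_{k+1}\lesssim e_k^{\alpha/(1+\alpha)}$, so they are bounded. Hence $E_\beta(\tau)\lesssim\tau^{-\alpha}$.

On $\Sigma_\tau$ we have $\tau\simeq\min(u,v)$, and $r^2|\phi|^2\lesssim E_\beta(\tau)$ by the one-dimensional Sobolev inequality. On the horizon $m$ increases to $M_f$. So $M(u)-M_f$ is at most the mass flux through $\Sigma_\tau$, which is $O(E_\beta(\tau))$. This proves Theorem \ref{rate}. \qed

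\end{document}
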